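\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cM}{\mathcal M}
\newcommand{\cV}{\mathcal V}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fM}{\mathfrak M}
\DeclareMathOperator{\OG}{OG}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\fib}{fib}

\title{Stable cohomology of loci of theta characteristics}
\author{Claude}
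\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the rational cohomology of the locus of spin curves whose theta
characteristic has exactly $r$ independent sections, for every $r$ and in every
degree, once the genus is large enough. It is a polynomial ring on the even kappa
classes and the Chern classes of the bundle of sections. We also prove a Lefschetz
theorem: the locus with at least $r$ sections has the same stable cohomology as the
component of the spin moduli space that contains it. The proof extends these loci
over curves with arbitrary singularities, where Poincar\'e duality becomes available.
\end{abstract}

\maketitle

\section{Introduction}

The stack $\cS_g$ of smooth complex curves $C$ of genus $g$ with a theta
characteristic $\theta$ is stratified by the loci
\[
\cS_g(r):=\{(C,\theta)\mid h^0(C,\theta)=r\}.
\]
The parity of $r$ distinguishes the two components $\cS_g^{\pm}$ \cite{Mumford}, and
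Harris \cite{Harris} showed that every component of $\cS_g(r)$ has codimension at most
$\binom r2$. Later work has mostly concerned whether this bound is attained
\cite{Teixidor,Farkas,Benzo}. The topology of the strata has remained largely unknown.

For the ambient space the answer is known in large genus. By theorems of Harer,
Madsen--Weiss and Galatius \cite{HarerSpin,MW,Galatius}, the rational cohomology of
$\cS_g^\pm$ stabilizes to $\Q[\kappa_1,\kappa_2,\dots]$. In this paper we prove the
corresponding form of Mumford's conjecture for every stratum.

\subsection*{The stable rational cohomology}
Let $V$ be the rank $r$ bundle on $\cS_g(r)$ with fiber $H^0(C,\theta)$, and let
$c_1,\dots,c_r$ be its Chern classes.

\begin{thm}\label{main}
Fix $r,d\ge 0$. For $g\gg0$, the map
\[
\Q[\kappa_2,\kappa_4,\kappa_6,\dots]\otimes\Q[c_1,\dots,c_r]\longrightarrow
H^*(\cS_g(r),\Q)
\]
is an isomorphism in degrees $\le d$.
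\end{thm}

\begin{remark}
Grothendieck--Riemann--Roch gives
$\frac{B_{j+1}(1/2)}{(j+1)!}\kappa_j=2\ch_j(V)$ for odd $j$, where $B_{j+1}$ is the
Bernoulli polynomial. For instance $\lambda_1=-4c_1$. The theorem says that stably
all classes are tautological, and that these are the only relations.
\end{remark}

\begin{cor}\label{picard}
Fix $r\ge1$. For $g\gg0$, the stack $\cS_g(r)$ is irreducible of codimension
$\binom r2$, and $\Pic(\cS_g(r))\otimes\Q$ is one dimensional, spanned by $\lambda_1$.
\end{cor}

\subsection*{A Lefschetz theorem}
Let $\cS_g(\ge r)\subseteq\cS_g^\pm$ be the closed locus where $h^0(\theta)\ge r$ and
$h^0(\theta)\equiv r \pmod 2$.

\begin{thm}\label{lefschetz}
Fix $r,d\ge0$. For $g\gg0$, the restriction
$H^i(\cS_g^\pm,\Q)\to H^i(\cS_g(\ge r),\Q)$ is an isomorphism for all $i\le d$.
\end{thm}

\subsection*{A comparison theorem}
Both results follow from a statement about a resolution of $\cS_g(\ge r)$. Consider
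pointed spin curves with an $r$-dimensional subspace of $H^0(\theta)$. Taking Taylor
expansions at the marked point embeds this space in a Grassmann bundle, which
parameterizes arbitrary $r$-dimensional spaces of jets. Theorem \ref{comparison} says
that this embedding is an isomorphism on stable rational cohomology, after a locus of
curves of large codimension is removed. The statement fails on individual fibers, most
of which are empty when $r\ge2$.

\subsection{Proof method and structure of paper}
We argue by induction on the cohomological degree, and we prove the comparison theorem
at the same time for families of singular curves. By induction, a class that violates
it extends over all curves with mild singularities. This partial compactification
receives maps from enough complete varieties that Poincar\'e duality detects the class.
On the other hand, such a class comes from the locus where $h^0(\theta)$ is bounded,
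and on that locus an arbitrarily long regular sequence of tautological classes
vanishes. We show that these two properties are incompatible.

In \S\ref{sec:singular} we introduce the families of singular spin curves and study
regular sequences in their cohomology. In \S\ref{sec:bounds} we show that the locus
where transversality fails has large codimension. In \S\ref{sec:comparison} we prove
the comparison theorem, and in \S\ref{sec:stable} we deduce the results above.

\subsection{Relation to other work}
Teixidor i Bigas \cite{Teixidor,TeixidorDivisor} determined the dimension of
$\cS_g(\ge r)$ for small $r$ and proved that the theta-null divisor is irreducible.
Farkas \cite{Farkas} conjectured that $\cS_g(\ge r)$ has a component of the expected
codimension for $g\ge\binom{r+1}2$, and Benzo \cite{Benzo} proved this. (These authors
index the locus by $r-1$.) We know of no earlier computation of the cohomology of
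$\cS_g(r)$ in positive degree for $r\ge2$ and large $g$.

Tosteson \cite{Tosteson} and Chen--Larson \cite{ChenLarson} computed the stable
cohomology of strata of differentials with many simple zeros. Their results do not
apply to squares of sections of $\theta$, which have no simple zeros. As in those
papers, we work globally over moduli and discard a locus of obstructed curves by
bounding its codimension.

Our use of a Gysin map to exclude extra cohomology goes back to Hartshorne's proof of
Barth's theorem \cite{Hartshorne}. We also use Mumford's description of $H^0(\theta)$
by isotropic subspaces \cite{Mumford}, Nagaraj's description of the conormal space of
a stratum by Wronskians \cite{Nagaraj}, the action of Laurent vector fields on moduli
\cite{ADKP}, and the stratification of singular curves by their normalizations
\cite{BGS}.

\subsection{Further questions}
We do not obtain an explicit stable range, and our induction would give a very poor
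one. Is the true range linear in $g$? Our argument also needs rational coefficients.
Does Theorem \ref{lefschetz} hold integrally?

\subsection{Notation}
\begin{itemize}
\item We work over $\C$. Cohomology has rational coefficients, and dimensions are
complex dimensions.
\item ``For $g\gg0$'' means for all $g$ above a bound that depends only on the integers
fixed in the statement. It never depends on the stacks or curves that appear.
\item $\psi$ is the cotangent class at the marked point $p$.
\item For an integral curve $C$ of arithmetic genus $g$, the normalization
$\nu:\tilde C\to C$ has genus $g-\delta$, and $q_1,\dots,q_n\in\tilde C$ are the points
over the singular points. We have $n\le2\delta$, and the conductor has order at most
$2\delta$ at each $q_i$. A superscript $\le D$ denotes the open locus $\delta\le D$.
\end{itemize}

\section{Families of singular spin curves}\label{sec:singular}

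\subsection{Definitions}
Let $\fM$ be the stack of integral projective curves $C$ of arithmetic genus $g$ with a
smooth point $p$.

\begin{defn}
Let $\fS$ be the stack of $(C,p)\in\fM$ together with a torsion free sheaf $F$ of rank
one and an isomorphism $F\cong\mathcal Hom(F,\omega_C)$. The \textbf{singularity}
$\Sigma$ of such a spin curve is the germ of these data along the singular set of $C$.
\end{defn}

The stack $\fS$ is a $\mu_2$-gerbe over the fixed locus of duality on the compactified
Jacobian, which is projective over $\fM$ \cite{AK}. So $\fS$ has finite type and
$\fS\to\fM$ is proper. The locus $\fS^{\le0}$ is the universal curve $\cS_{g,1}$ over
$\cS_g$.

On a punctured disc around $q_i$ with coordinate $t_i$, the sheaf $F$ has a generator
whose square is $dt_i$ or $dt_i/t_i$. Squares of sections of $F$ lie in $\omega_C$, so
relative to these generators the sections of $F$ have poles of order at most $\delta$.
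By self-duality, $F$ contains every section that vanishes to order $\delta+1$ at all
the $q_i$. Thus the singularities with given $\delta$ form a bounded family.

Choose a coordinate $z$ at $p$ and a square root of $dz$. Put
\[
H=\big(z^{-g}\C[[z]]/z^g\C[[z]]\big)\,dz^{1/2},\qquad
\Lambda=\big(\C[[z]]/z^g\C[[z]]\big)\,dz^{1/2}.
\]
For the residue pairing on $H$, both $\Lambda$ and $W=H^0(F(gp))$ are maximal isotropic
subspaces, and $W\cap\Lambda=H^0(F)$. This defines a map
\[
\varphi:\fS\longrightarrow[\OG/G].
\]
Here $\OG$ is the variety of maximal isotropic subspaces of $H$. The group $G$, through
which changes of $(z,dz^{1/2})$ act, is an extension of $\mathbb G_m$ by a unipotent
group. It lies in the stabilizer $\Pi\subset\mathrm{SO}(H)$ of $\Lambda$. The orbits of
$\Pi$ are the loci $O_k=\{\dim W\cap\Lambda=k\}$. The orbit $O_k$ has codimension
$\binom k2$ and conormal space $\bigwedge^2(W\cap\Lambda)$, and it is an affine bundle
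of rank $\binom{g-k}2$ over $\Gr(k,\Lambda)$.

For odd $j$ we put $\chi_j=\ch_j(W)-\ch_j(H/\Lambda)\in H^{2j}(\fS)$. This is the $j$th
Chern character of the derived pushforward of $F$.

\subsection{Local stacks}
We first separate the deformations of $\Sigma$ from the remaining moduli.

\begin{lem}\label{product}
Let $S\to\fS$ be a smooth chart and let $s\in S$. The analytic germ $(S,s)$ is a product
$S_0\times B$, with $B$ smooth, such that the following hold.
\begin{enumerate}
\item Near the singular points, the family is pulled back from a formally miniversal
deformation of $\Sigma$ over $S_0$.
\item $T_sB$ consists of all tangent vectors that deform $\Sigma$ trivially. The
corresponding deformations are those obtained by regluing a disc around $p$ along a
Laurent vector field.
\item $\dim S_0$ is bounded in terms of $\delta$, and
$\dim B-\dim(S/\fS)\ge3(g-\delta)-2$.
\item If $g-\delta\ge2$, normalization defines a submersion $B\to\cM_{g-\delta,n}$.
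\end{enumerate}
\end{lem}

\begin{proof}
Deformations of smooth affine spin curves are trivial. So by formal gluing, the map
from deformations of the whole spin curve to deformations of $\Sigma$ is formally
smooth. Its kernel on tangent spaces is $H^1(C,\Theta(-p))$, where $\Theta$ is the sheaf
of vector fields that preserve $\mathcal O_C$ and $F$. In characteristic zero,
derivations lift to the normalization and preserve the singular set. Hence for large $m$
\[
\nu_*T_{\tilde C}\big(-m\textstyle\sum q_i\big)\subseteq\Theta\subseteq
\nu_*T_{\tilde C}\big(-\sum q_i\big).
\]
In particular $H^1(C-p,\Theta)=0$, so every class in $H^1(C,\Theta(-p))$ comes from a
Laurent vector field at $p$.

We can reglue along such a vector field in the whole family over $(S,s)$. Because the
chart is smooth, this gives a vector field on $S$ that lifts to the family of spin
curves away from $p$. Vector fields tangent to the fibers of $S\to\fS$ also lift. Among
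all these, choose vector fields whose values at $s$ form a basis of the space described
in (2). Integrating them and their lifts one after another gives the product
decomposition, with (1) and (2).

The second inclusion above has finite colength. This gives (4), and it gives
$-\chi(\Theta(-p))\ge3(g-\delta)-2$, which is the bound on $\dim B$. Finally, every
singularity with invariant $\delta$ occurs on a curve with rational normalization.
These lie in a single stack of finite type, so $\dim S_0$ is bounded.
\end{proof}

Call a holomorphic map $u:S\to\fS$ from a complex space \textbf{versal} if at every
point it induces a formally versal deformation of the singularity. By Lemma
\ref{product}, such a map locally lifts to a map $S_0\times A\to S_0\times B$ over
$S_0$, with $A$ smooth. Call two versal maps $u,u':S\to\fS$ \textbf{matched} if their
families are isomorphic over $S$ near the singular points.

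\begin{defn}
We define \textbf{complete local stacks} $X\to\fS$ inductively, together with
identifications $u^*X=u'^*X$ over $S$ for all matched pairs. A reduced locally closed
substack of $X$ is \textbf{invariant} if these identifications preserve it. The complete
local stacks are obtained from $\fS_{\rm red}$ by finitely many operations of two kinds:
\begin{enumerate}
\item passing to an invariant closed substack;
\item passing to the functorial resolution of singularities.
\end{enumerate}
A \textbf{local stack} is an invariant open substack of a complete local stack.
\end{defn}

The resolution in (2) is projective, is an isomorphism over the smooth locus, and
commutes with smooth morphisms and analytification \cite{Temkin}. Let us check that the
definition makes sense. The chart $S_0\times B$ is matched with its composite with the
projection to $S_0\times\{0\}$. So once the identifications are given, $X$ has the
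local form
\begin{equation}\label{localform}
X_0\times B\longrightarrow S_0\times B,
\end{equation}
and so does every invariant substack. Its pullback along a versal map is locally
$X_0\times A$. Therefore reductions, closures, singular loci and resolutions commute
with versal pullback. In particular the identifications lift to the resolution, and
closures and singular loci of invariant substacks are invariant.

Every invariant locally closed substack of a local stack is local. Every smooth local
stack is a dense open substack of a smooth complete one: take the closure and resolve.
Complete local stacks are proper over $\fS$, and $\dim X_0\le\dim S_0$ in
\eqref{localform}. The basic example of a smooth local stack is $\cS_{g,1}$.

\subsection{Regular sequences}
We use the following form of stability for spin mapping class groups
\cite{HarerSpin,Galatius,RW}. Each component of the moduli space of spin surfaces of
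genus $\gamma$, with any fixed boundary and boundary condition, has rational cohomology
$\Q[\kappa_1,\kappa_2,\dots]$ in a range of degrees that tends to infinity with
$\gamma$. By the Gysin sequence, an additional marked point adds the free generator
$\psi$.

\begin{prop}\label{layers}
For every $D$ there is an integer $s=s(D)$ with the following property. Fix $d$, let
$g\gg0$, let $\bar X$ be a complete local stack, and let
$\rho:\bar X^{\le D}\to\fS^{\le D}$ be the projection. Then $R\rho_*\Q$ is an iterated
extension of at most $s$ complexes $\cL$ for which $H^*(\fS^{\le D},\cL)$ is a free
$\Q[\chi_1,\chi_3,\dots]$-module through degree $d$.
\end{prop}

\begin{proof}
Let $i:\fS^{\delta,n}\to\fS^{\le D}$ be the locus with given $\delta$ and $n$. Over a
discrete valuation ring, a family with constant $\delta$ has a simultaneous
normalization \cite{Teissier}, on which the conductor is a relative divisor. So $n$ can
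only drop in the special fiber, and $\fS^{\delta,n}$ is locally closed. Filtering by
supports and then by truncation, we take as layers the complexes
\[
\cL=Ri_*\mathcal H[-k],\qquad \mathcal H=\mathcal H^k(i^!R\rho_*\Q).
\]
By \eqref{localform}, $\mathcal H=0$ unless $0\le k\le 2\dim S_0+1$. So the number of
layers is bounded in terms of $D$. For $\delta=0$ the sheaf $\mathcal H$ is constant,
and only the last paragraph of this proof is needed. Assume $\delta>0$.

The number of points $q_i$ of each of the two types, $dt_i$ and $dt_i/t_i$, is locally
constant on the stratum, and we fix it. Let $P$ parameterize smooth curves
$(\tilde C,p,q_1,\dots,q_n)$ of genus $g-\delta$ with a spin structure away from the
$q_i$ and a framing at each $q_i$. A framing is a coordinate $t_i$ to sufficiently high
order, with a square root of $dt_i$ or $dt_i/t_i$. Let $T$ be the variety of local
choices for $\mathcal O_C$ and $F$ in these coordinates. Let $\Gamma$ be the algebraic
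group that changes and permutes the framings. The map
$[(P\times T)/\Gamma]\to\fS^{\delta,n}$ is bijective on points and on automorphism
groups. By simultaneous normalization it is proper, so it is a homeomorphism.

We claim that $\mathcal H$ is constant on each component of each $P\times\{\tau\}$. Any
path or loop in $P$ can be made real analytic, and then extends to a holomorphic map
from a thin disc or annulus $A$. After shrinking $A$, the framings extend to holomorphic
coordinates on discs of a fixed radius. Take the deformation over $S_0$ of the
singularity $\tau$. It is trivial along a small annulus in each branch, so we can use
the coordinates to glue it into every curve of the family over $A$. This gives a versal
map $A\times S_0\to\fS$ that is matched with one that is constant in $A$. By the local
product structure, the formation of $\mathcal H$ commutes with versal pullback. So
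$\mathcal H$ is constant along $A$, which proves the claim.

Thus $\mathcal H$ is pulled back from $[(\pi_0P\times T)/\Gamma]$, and the stratum is a
fiber bundle over this base whose fibers are the components of $P$. On a fiber, the
framings trivialize all contributions from the $q_i$ to Grothendieck--Riemann--Roch.

So on each fiber $\chi_j$ restricts to $\frac{B_{j+1}(1/2)}{(j+1)!}\kappa_j$, and the
coefficient is nonzero for odd $j$. Hence $\psi$, the $\chi_j$, and the even kappa
classes of $\tilde C$ restrict to free generators of the stable cohomology of the fiber.
The proposition follows from the Leray--Hirsch theorem.
\end{proof}

Let $x_1,\dots,x_l\in H^*(\fS)$ be given by nonzero homogeneous polynomials of positive
degree in pairwise disjoint sets of the variables $\chi_j$. Define complexes on $\fS$ by
\[
K_j=\bigotimes_{i\le j}\fib\big(x_i:\Q\to\Q[\deg x_i]\big),
\]
so that there are maps $K_l\to\dots\to K_1\to K_0=\Q$.

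\begin{cor}\label{ghost}
Fix $D$, $d$ and the polynomials $x_i$, and let $s=s(D)$. For $g\gg0$ and every complete
local stack $\bar X$, the map
$H^i(\bar X^{\le D},K_{j+s})\to H^i(\bar X^{\le D},K_j)$ is zero for $i\le d$ and
$j+s\le l$.
\end{cor}

\begin{proof}
Apply Proposition \ref{layers} in degrees up to $d+\sum\deg x_i+1$. The $x_i$ form a
regular sequence on any free module. So in the relevant degrees,
$H^*(\cL\otimes K_{j-1})$ is a shift of $H^*(\cL)/(x_1,\dots,x_{j-1})$, and $x_j$ acts
injectively on it. Therefore $H^i(\cL\otimes K_j)\to H^i(\cL\otimes K_{j-1})$ is zero
for each layer.

The rest is the usual ghost lemma. A class in $H^i(R\rho_*\Q\otimes K_{j+s})$ maps to
zero in the top layer after one step. It then lifts to the extension of the other $s-1$
layers, and we conclude by induction on the number of layers.
\end{proof}

\section{Dimension bounds}\label{sec:bounds}

\begin{defn}
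A spin curve is \textbf{unobstructed} if the Wronskian
$s_1\wedge s_2\mapsto s_1\,ds_2-s_2\,ds_1$ is injective on $\bigwedge^2H^0(F)$. For
$X\to\fS$ we write $X^\circ$ for the unobstructed locus.
\end{defn}

\begin{lem}\label{transverse}
$\fS^\circ$ is open. For every smooth local stack $X$, the map $X^\circ\to[\OG/\Pi]$ is
smooth.
\end{lem}

\begin{proof}
Regluing along $v(z)\partial_z$ moves $W$ by the Lie derivative
$s\mapsto vs'+\frac12v's$. The pairing of this tangent vector with the conormal vector
$s_1\wedge s_2$ is
\[
\operatorname{Res}_p\, s_1\big(vs_2'+\tfrac12v's_2\big)\,dz
=\tfrac12\operatorname{Res}_p\, v\,(s_1s_2'-s_1's_2)\,dz .
\]
By Lemma \ref{product}(2), a curve is therefore unobstructed exactly when
$B\to[\OG/\Pi]$ is smooth. This smoothness persists on the nearby slices
$\{y\}\times B$, along which the singularity is again constant. So the constructible set
$\fS^\circ$ is open. The second statement follows from \eqref{localform}.
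\end{proof}

The main result of this section is the following bound.

\begin{prop}\label{bound}
Fix $n,e,c$. Consider the curves $(C,q_1,\dots,q_n)\in\cM_{g,n}$ that carry a line
bundle $\theta$ with $\theta^2\cong K_C(\sum e_iq_i)$ and $0\le e_i\le e$, for which the
Wronskian is not injective on $\bigwedge^2H^0(\theta)$. For $g\gg0$ they form a set of
codimension greater than $c$.
\end{prop}

Every spin curve has $F\subseteq\nu_*\theta$ for such a line bundle on $\tilde C$, with
$e=2\delta+1$. So Lemma \ref{product}(4) and \eqref{localform} give:

\begin{cor}\label{badcodim}
Fix $D,c$. For $g\gg0$ and every local stack $X$ with $\delta\le D$, the complement of
$X^\circ$ has codimension greater than $c$ at each of its points.
\end{cor}

To prove Proposition \ref{bound}, we show that every subvariety of small codimension
degenerates to a curve with a general component of large genus. We then show that this
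component admits no relation among Wronskians.

\subsection{Subvarieties of small codimension}

\begin{lem}\label{nonzero}
An irreducible closed subvariety $Z\subseteq\cM_g$ of codimension $c\le g-3$ has nonzero
class in $H^{2c}(\cM_g)$.
\end{lem}

\begin{proof}
If the class vanishes, then $[\bar Z]$ is pushed forward from the normalized boundary
divisors of $\overline{\cM}_g$ \cite[8.2.8]{Deligne}. The class $\lambda_g\lambda_{g-1}$
vanishes on these \cite{Faber}. So it suffices to show that
$\int_{\bar Z}\lambda_g\lambda_{g-1}\lambda_1^{g-2-c}>0$. This Chern number is the
integral over $Z$ of the Chern forms of the Hodge metric \cite[\S5]{Kollar}.

Let $\omega_1,\dots,\omega_g$ be an orthonormal basis of $E=H^0(K_C)$, and regard
quadratic differentials as cotangent vectors to $\cM_g$. The curvature of the Hodge
bundle is a positive multiple of the matrix
$\big(\sum_k\omega_i\omega_k\wedge\overline{\omega_j\omega_k}\big)_{ij}$. By Wick's
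formula, its principal minor with index set $I$ contributes to the Chern form a positive
multiple of the average of
\[
\textstyle\bigwedge_{i\in I}\sqrt{-1}\;\omega\omega_i\wedge\overline{\omega\omega_i}
\]
over a standard Gaussian vector $\omega\in E$. So the integrand is nonnegative. The form
representing $\lambda_1$ is positive definite at a nonhyperelliptic curve, and a general
point $C$ of $Z$ is nonhyperelliptic. Hence the integrand is positive at $C$ if for some
$\omega,\omega',k$ the $2g-1$ covectors
\[
\omega\omega_i\quad(1\le i\le g),\qquad\omega'\omega_i\quad(i\ne k)
\]
are independent modulo the conormal space $N\subset H^0(K_C^2)$ of $Z$.

Let $\Delta$ be a general effective divisor of degree $c=\dim N$. No nonzero element of
$N$ vanishes on $\Delta$. Since $c\le g-3$, the general position theorem shows that
$K_C-\Delta$ has no base points. Choose $\omega,\omega'$ whose divisor of common zeros is
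$\Delta$. Then $\omega E+\omega'E$ meets $N$ trivially. It has dimension
$2g-h^0(\Delta)=2g-1$ by the base point free pencil trick. Any $k$ for which $\omega_k$
occurs in $\omega$ now works.
\end{proof}

\begin{lem}\label{tail}
Fix $n,c$. There is an $h$ such that the following holds for $g\gg0$. Let
$Z\subseteq\cM_{g,n}$ be irreducible and closed of codimension at most $c$, and let
$(C_0,x)\in\cM_{g-h,1}$. Then $\bar Z\subseteq\overline{\cM}_{g,n}$ contains a curve
obtained by attaching $C_0$ at $x$ to a stable curve of genus $h$ that carries all the
marked points.
\end{lem}

\begin{proof}
Let $Z'$ be the closure of $Z$ in the $n$-fold fiber product $\mathcal C^n$ of the
universal curve. Multiply $[Z']$ by a suitable power of a relatively ample class and
push it forward to $\cM_g$. We get a positive multiple of the class of the image of
$Z'$. So $[Z']\ne0$ by Lemma \ref{nonzero}.

Consider the space of smooth curves of genus $h$ with a point $y$, a nonzero tangent
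vector at $y$, and $n$ further points different from $y$, which may coincide. On a
compact subset of this space, plumbing $y$ to $x$ with a small parameter defines a map
to $\mathcal C^n$. If $h$ and the compact set are large, this map is injective on
cohomology in degrees $\le2c$. This is Harer stability \cite{Harer}, applied to each
diagonal stratum as in \cite{Looijenga}. So the image meets $Z'$ for every small value
of the parameter. Choose points of $Z$ close to these intersection points, let the
parameter tend to zero, and take a limit in $\overline{\cM}_{g,n}$.
\end{proof}

\subsection{Wronskians on a general curve}

\begin{lem}\label{general}
Fix $a\ge1$. Let $(C_0,x)$ be a general pointed curve of genus $\gamma\gg0$. Then for
every theta characteristic $\theta_0$, the Wronskian is injective on
$\bigwedge^2H^0(\theta_0(ax))$.
\end{lem}

\begin{proof}
Fix a parity. The corresponding component of $\cS_{\gamma,1}$ is irreducible and finite
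over $\cM_{\gamma,1}$. Let $k(\gamma)$ be the dimension of the kernel at its general
point $(C_0,x,\theta_0)$. It suffices to show that
$k(\gamma+1)\le\max(k(\gamma)-1,0)$.

Choose general points $q,q'\in C_0$ with coordinates $u,v$, and glue by $uv=t^2$. Extend
$\theta_0$ across the neck as the sheaf generated by $du^{1/2}$ and $dv^{1/2}$, with
relations
\[
u\,dv^{1/2}=\sqrt{-1}\,t\,du^{1/2},\qquad v\,du^{1/2}=-\sqrt{-1}\,t\,dv^{1/2}.
\]
This is a family of spin curves $(C_t,F_t)$ of genus $\gamma+1$. At $t=0$ the sheaf is
the pushforward of $\theta_0$, so the parity is unchanged. A general spin curve has
$h^0(\theta_0)\le1$, so $H^1(\theta_0(ax))=0$. The spaces $H^0(F_t(ax))$ therefore form
a vector bundle near $t=0$.

On the neck, a section has the form
\[
s=f(u,t)\,du^{1/2}+\tilde f(v,t)\,dv^{1/2}
=\big(f(u,t)+\sqrt{-1}\,t\,u^{-1}\tilde f(t^2/u,t)\big)\,du^{1/2}.
\]
The coefficient of $u^{-2}$ in the Wronskian of $s_1$ and $s_2$ is thus
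\[
-\sqrt{-1}\;t\,\big(s_1(q)s_2(q')-s_1(q')s_2(q)\big)+O(t^2),
\]
where the values at $q,q'$ are taken at $t=0$. So the limit of the kernels as $t\to0$
lies in the kernel for $C_0$, and it is also annihilated by evaluation at $(q,q')$. If
$k(\gamma)>0$ this is a nontrivial condition, because $q,q'$ are general. Semicontinuity
gives the inequality.
\end{proof}

\begin{proof}[Proof of Proposition \ref{bound}]
The set is constructible. Suppose it contains a dense open subset of an irreducible $Z$
of codimension at most $c$. Take $h$ from Lemma \ref{tail}, put $a=h+ne$, and take
$(C_0,x)$ of genus $g-h$ from Lemma \ref{general}. There is a family of stable curves
over a discrete valuation ring whose generic fiber lies in the set and whose special
fiber is as in Lemma \ref{tail}. After a finite base change, $\theta$ and a nonzero
relation among Wronskians are defined on the generic fiber.

After a further base change, we can scale a rational section of $\theta$ so that its
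square has neither a zero nor a pole along $C_0$. Half the divisor of this square
extends $\theta$ across $C_0-x$. The restriction to $C_0-x$ is a square root of the
canonical bundle. Since a canonical divisor has even degree, it comes from a theta
characteristic $\theta_0$ on $C_0$.

The sections of $\theta$ that are regular along $C_0$ form a lattice, whose reduction
injects into $H^0(C_0-x,\theta_0)$. For a section $s$ with nonzero reduction, the
differential $s^2$ has at most $2g-2+ne$ zeros on the generic fiber. Its reduction has
at most this many zeros on $C_0-x$, and hence a pole of order at most $2h+ne$ at $x$. So
the lattice reduces into $H^0(\theta_0(ax))$. A primitive multiple of the relation then
reduces to a nonzero relation, which contradicts Lemma \ref{general}.
\end{proof}

\section{Proof of the comparison theorem}\label{sec:comparison}

Fix $r$, and let
\[
\tilde\Omega=\{(V,W)\in\Gr(r,\Lambda)\times\OG\mid V\subseteq W\}.
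\]
This is a bundle over $\Gr(r,\Lambda)$ whose fiber is the orthogonal Grassmannian of
$V^\perp/V$. So it is smooth of dimension $\dim\OG-\binom r2$. Its part over $O_k$ is a
$\Gr(r,k)$-bundle, of codimension $\binom{k-r}2$ in $\tilde\Omega$.

For a smooth local stack $X$, let $\Gr_X\to X^\circ$ be the Grassmann bundle with fiber
$\Gr(r,\Lambda)$. Let $Z_X\subseteq\Gr_X$ be the pullback of $\tilde\Omega$, which
parameterizes subspaces $V\subseteq H^0(F)$. By Lemma \ref{transverse}, $Z_X$ is smooth,
and the projection $\pi:Z_X\to X^\circ$ is proper of relative dimension $-\binom r2$.

\begin{thm}\label{comparison}
Fix $r,d,\delta_0$. For $g\gg0$ and every smooth local stack $X$ with
$\delta\le\delta_0$, we have $H^i(\Gr_X,Z_X)=0$ for all $i\le d$.
\end{thm}

\subsection{Complete families}
The stack $\fM$ is not separated. We obtain complete families by adding a function. Let
$\tilde\cV$ parameterize $(C,p)\in\fM$ with a function $f$ that is regular on $C-p$ and
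has a pole of order exactly $2g$ at $p$. Let $\cV=[\tilde\cV/\mathbb G_m]$, where
$\mathbb G_m$ scales $f$. By Riemann--Roch, $\cV\to\fM$ is an affine bundle of rank $g$.

The discriminant of $\mathcal O(C-p)$ over $\C[f]$ is a polynomial of degree $4g-1$,
which we normalize to be monic. It equals the discriminant for $\tilde C$ times the
square of a polynomial of degree $\delta$, whose roots are the $f(q_i)$.

\begin{lem}\label{proper}
The map $\disc:\tilde\cV\to\mathbb A^{4g-1}$ is proper.
\end{lem}

\begin{proof}
We check the valuative criterion. Let $R$ be a discrete valuation ring, and let
$(C,p,f)$ be defined over its fraction field, with discriminant defined over $R$. Let
$\mathcal N$ be the normalization of $\bP^1_R$ in the function field of $C$. The roots
of the discriminant stay away from $\infty$. By Abhyankar's lemma, after a finite base
change $\mathcal N\to\bP^1_R$ is \'etale over the generic point of the special fiber and
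has the form $z\mapsto z^{2g}$ near $\infty$. The special fiber of $\mathcal N$ is then
reduced. It is irreducible because each component passes through the unique point over
$\infty$, which is smooth.

Consider the subalgebra of $f_*\mathcal O_{\mathcal N}$ consisting of the sections that
lie in $f_*\mathcal O_C$ on the generic fiber. It is reflexive on the regular surface
$\bP^1_R$, hence locally free, and it defines the required extension. Any other extension
is locally free and agrees with this one in codimension one, so the two are equal.
\end{proof}

Removing $\disc^{-1}(0)$ and dividing by $\mathbb G_m$, we get a proper map from a
Deligne--Mumford open substack of $\cV$ to a weighted projective space $\bP$ of dimension
$4g-2$. On the removed locus, $\tilde C\to\bP^1$ is branched over only two points, so
$\delta=g$. For fixed $D$ and $g\gg0$ we have three estimates.

\begin{enumerate}
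\item[(a)] The fibers of $\fS^{\le D}\times_\fM\cV\to\bP$ have dimension bounded in terms
of $D$. Indeed, the discriminant leaves finitely many choices for $(\tilde C,f)$, the
$q_i$, and the spin structure away from the $q_i$. What remains is the choice of a
singularity.
\item[(b)] The image in $\bP$ of the locus $\delta>D$ has codimension greater than $D$.
Indeed, the discriminant is divisible by the square of a polynomial of degree $D+1$.
\item[(c)] The image in $\bP$ of the obstructed curves with $\delta\le D$ has codimension
greater than $D$. Indeed, $(\tilde C,q_i,p,f)$ determines the discriminant up to finitely
many choices. By Proposition \ref{bound}, these data vary in dimension less than
\[
\big(3(g-\delta)-3+n-D\big)+1+(g+\delta)\le4g-2-D.
\]
\end{enumerate}

\subsection{Detecting classes by pushforward}

\begin{prop}\label{detect}
Fix $r,d,\delta_0$. There are integers $D\ge\delta_0$ and $m$ such that the following
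holds for $g\gg0$. Let $\bar X$ be a smooth complete local stack, let $X\subseteq\bar X$
be a dense invariant open substack with $\delta\le\delta_0$, and put $Y=\bar X^{\le D}$.
Suppose $\alpha\in H^{d-1}(Z_Y)$ has nonzero restriction to $Z_X$. Then there is a
$\beta\in H^{2m-d+1}(Z_Y)$ such that $\pi_*(\alpha\beta)\ne0$ in $H^*(Y^\circ)$.
\end{prop}

\begin{proof}
Pulling back along $\cV\to\fM$ does not change cohomology. Choose a component $Z$ of
$Z_Y\times_\fM\cV$ such that $\alpha$ is nonzero on its part over $X$. By Lemma
\ref{product}(3),
\[
N:=\dim Z\ \ge\ \dim\bP-3\delta_0-\tbinom r2.
\]
Let $Z'\subseteq Z$ be the open part over $X$ where $h^0(F)\le r+d+1$. The last condition
removes a set of codimension at least $d$, so $\alpha|_{Z'}\ne0$. By (a) and the bound on
$\dim X_0$, the fibers of $Z'\to\bP$ have dimension at most some $e=e(r,d,\delta_0)$. Put
\[
m=d+e,\qquad D=m+3\delta_0+\tbinom r2 .
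\]
These numbers depend only on $r,d,\delta_0$.

Embed $\bP$ in a projective space, and let $L$ be a general linear subspace of
codimension $N-m$. A subscript $L$ denotes the preimage of $L$. The pushforward of
$\Q_{Z'}$ to $\bP$ lies in perverse degrees $\ge N-e$. So by Artin vanishing and generic
base change \cite{BBD}, applied to one hyperplane at a time,
$H^i(Z')\to H^i(Z'_L)$ is injective for $i\le m-e=d$. Hence $\alpha|_{Z_L}\ne0$.

We have $\dim(L\cap\bP)\le D$, so $L$ misses the images in (b) and (c). By Lemma
\ref{proper} and the properness of $\bar X\to\fM$, the stacks $Z_L$ and
$Y_L:=(Y^\circ\times_\fM\cV)_L$ are proper. They are smooth by Bertini's theorem, and
$\dim Z_L=m$.

We next find $\beta\in H^*(Z)$ with $\int_{Z_L}\alpha\beta\ne0$. Choose a proper,
generically finite surjection $Z^\flat\to Z$ from a smooth quasi-projective variety. As
$L$ varies in a dense open set, the $Z^\flat_L$ form a smooth projective family, and
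$\alpha$ restricts to a nonzero monodromy invariant class. The monodromy is semisimple
\cite[4.2.6]{Deligne}, so $\alpha$ pairs nontrivially with another invariant class. By
the global invariant cycle theorem \cite[4.1.1]{Deligne}, that class extends to the
variety of all pairs $(z,L)$ with $z\in Z^\flat_L$. This is a Grassmann bundle over
$Z^\flat$, whose cohomology is generated by $H^*(Z^\flat)$ and by classes pulled back
from the space of all $L$. So the invariant class is restricted from $Z^\flat$. We push
it forward to $Z$, and extend by zero on the other components, to obtain $\beta$.

Finally, Gysin maps commute with transverse base change, so
$\int_{Y_L}\pi_*(\alpha\beta)=\int_{Z_L}\alpha\beta\ne0$.
\end{proof}

\subsection{The induction}
The last ingredient is a supply of relations on the locus where $h^0$ is bounded.

\begin{lem}\label{relations}
Fix $k,l$, and let $j:U\to\fS$ be the open locus $h^0(F)\le k$. There are polynomials
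$x_1,\dots,x_l$ as in Corollary \ref{ghost}, independent of $g$, such that the natural
map $j_!\Q\to\Q$ factors through $K_l\to\Q$.
\end{lem}

\begin{proof}
On a locus where $h^0(F)$ is constant, the map $W\to H/\Lambda$ has kernel $H^0(F)$ and
cokernel $H^0(F)^\vee$. So for odd $i$ we have $\chi_i=2\ch_i(H^0(F))$. This is a fixed
multiple of the $i$th power sum of $k$ Chern roots, some of which may be zero. Any $k+1$
power sums in $k$ variables satisfy a nonzero homogeneous relation. The corresponding
polynomial in the $\chi_i$ vanishes on each of the $k+1$ strata of $U$, so its
$(k+1)$st power vanishes on $U$.

Using $l$ disjoint sets of variables, we obtain $x_1,\dots,x_l$ with $x_i|_U=0$. Then
$j_!\Q\to\Q$ lifts to each $\fib(x_i)$. Since $j_!\Q\otimes j_!\Q=j_!\Q$, the tensor
product of these lifts is the required factorization.
\end{proof}

\begin{proof}[Proof of Theorem \ref{comparison}]
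We use induction on $d$, for all $\delta_0$ at once. The case $d=-1$ is trivial. Write
$X$ as a dense open substack of a smooth complete local stack $\bar X$. Take $D$, $m$ and
$Y=\bar X^{\le D}$ from Proposition \ref{detect}.

\emph{Step 1: classes extend to $Y$.}
Stratify $Y-X$ by iterated singular loci. The strata $Y_1$ are smooth local stacks with
$\delta\le D$. By Lemma \ref{transverse}, both $\Gr_Y$ and $Z_Y$ are transverse to them.
We add the strata to $X$ one at a time. By the Gysin sequence, the obstruction to
extending a relative class of degree $d$ over a component of $Y_1$ of codimension
$c\ge1$ lies in $H^{d+1-2c}(\Gr_{Y_1},Z_{Y_1})$. This group vanishes by induction. So
\[
H^d(\Gr_Y,Z_Y)\longrightarrow H^d(\Gr_X,Z_X)
\]
is surjective. It remains to show that every $t\in H^d(\Gr_Y,Z_Y)$ maps to zero.

\emph{Step 2: $t$ lifts to coefficients in $K_{2s}$.}
Let $\varpi:\Gr_Y\to Y^\circ$ be the projection, and put
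$\cE=\fib(R\varpi_*\Q\to R\pi_*\Q)$, so that $t\in H^d(Y^\circ,\cE)$. At a curve with
$h^0(F)=k'$, the stalk of $\cE$ is $H^*(\Gr(r,g),\Gr(r,k'))$. This vanishes in degrees
$\le d$ if $k'>r+d$. Let $s=s(D)$, and apply Lemma \ref{relations} with $k=r+d$ and
$l=2s$. Then $\tau_{\le d}\cE=\tau_{\le d}\cE\otimes j_!\Q$. Since $t$ comes from
$H^d(\tau_{\le d}\cE)$, it lifts to a class $t_{2s}\in H^d(\cE\otimes K_{2s})$. Let
$t_s\in H^d(\cE\otimes K_s)$ be the image of $t_{2s}$.

All degrees that occur below are bounded in terms of $r,d,\delta_0$. The stack $Y$ is
smooth, and each $K_j$ is a finite extension of shifts of $\Q$. So by Corollary
\ref{badcodim}, in these degrees Corollary \ref{ghost} holds with $Y^\circ$ in place of
$Y$.

\emph{Step 3: $t$ comes from $Z_Y$.}
The complex $R\varpi_*\Q$ is a sum of shifts of $\Q$. By Corollary \ref{ghost}, applied
to $K_{2s}\to K_s$, the image of $t_s$ in $H^d(\Gr_Y,K_s)$ is zero. Hence
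$t_s=\partial\alpha_s$ for some $\alpha_s\in H^{d-1}(Z_Y,K_s)$. Let
$\alpha\in H^{d-1}(Z_Y)$ be the image of $\alpha_s$. Then $t=\partial\alpha$.

\emph{Step 4: $\alpha$ vanishes on $Z_X$.}
Let $\beta\in H^{2m-d+1}(Z_Y)$. Tensoring the Gysin map with $K_s\to\Q$ shows that
$\pi_*(\alpha\beta)$ is the image of $\pi_*(\alpha_s\beta)$ under
$H^*(Y^\circ,K_s)\to H^*(Y^\circ,\Q)$. This map is zero by Corollary \ref{ghost}. So
$\pi_*(\alpha\beta)=0$ for all $\beta$, and Proposition \ref{detect} gives
$\alpha|_{Z_X}=0$. Therefore $t=\partial\alpha$ maps to zero in $H^d(\Gr_X,Z_X)$.
\end{proof}

\section{Stable cohomology of the strata}\label{sec:stable}

We now restrict to the components of $\cS_{g,1}$ and $\OG$ on which $h^0\equiv r\pmod2$.
Let $S^\circ$ be the unobstructed part of this component of $\cS_{g,1}$. Put
$R=\Q[\kappa_2,\kappa_4,\dots]$.

\subsection{Comparison with the orthogonal Grassmannian}
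For a $\Pi$-equivariant constructible complex $\cA$ on $\OG$, pullback and multiplication
by monomials in the even kappa classes give a natural map
\[
R\Gamma_G(\OG,\cA)\otimes R\longrightarrow R\Gamma(S^\circ,\varphi^*\cA).
\]
Let $\Phi(\cA)$ be its fiber. The functor $\Phi$ is exact. If $\cA$ lies in degrees
$\ge a$, then so does $\Phi(\cA)$. For a $\Pi$-variety $f:O\to\OG$ we write
$\Phi(O)=\Phi(Rf_*\Q)$. By Lemma \ref{transverse} and smooth base change, $\Phi(O)$
compares $H^*_G(O)\otimes R$ with the cohomology of the pullback of $O$ to $S^\circ$.

\begin{prop}\label{orbits}
Fix $r,d$. For $g\gg0$, the complexes $\Phi(\OG)$ and $\Phi(O_r)$ have no cohomology in
degrees $\le d$.
\end{prop}

\begin{proof}
In low degrees $H^*_G(\OG)=\Q[\psi,\chi_1,\chi_3,\dots]$. By stability and Corollary
\ref{badcodim}, $H^*(S^\circ)=\Q[\psi,\kappa_1,\kappa_2,\dots]$ in low degrees. Since
$\chi_j$ is a nonzero multiple of $\kappa_j$, the claim holds for $\OG$, and hence for
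$\Gr(r,\Lambda)\times\OG$.

The inclusion $\tilde\Omega\subseteq\Gr(r,\Lambda)\times\OG$ is an isomorphism on
cohomology in low degrees, because this is so on the fibers over $\Gr(r,\Lambda)$. By
Theorem \ref{comparison} for $X=\cS_{g,1}$, the same holds after pulling back to
$S^\circ$. So $\Phi(\tilde\Omega)$ vanishes in any fixed range of degrees for $g\gg0$.

We now use induction on $d$, for all $r$ at once. The orbit $O_r$ is open in
$\tilde\Omega$. Its complement is stratified by Grassmann bundles over the $O_k$ with
$k=r+2,r+4,\dots$, of codimension $c_k=\binom{k-r}2\ge1$. By the Gysin sequences, it
suffices to know that $\Phi(O_k)$ vanishes in degrees $\le d+1-2c_k$. This is automatic
when $2c_k>d+1$. For the remaining values of $k$, which are bounded in terms of $r$ and
$d$, it holds by induction.
\end{proof}

\subsection{Restoring the obstructed locus}
The loci we study may be singular along the obstructed curves. The following consequence
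of a theorem of Faltings shows that this does not affect their stable cohomology.

\begin{lem}\label{depth}
Let $M$ be a smooth variety, and let $Z\subseteq M$ be closed with all components of
codimension at most $c$, where $c\ge1$. Let $B\subseteq Z$ be closed of codimension at
least $n$ in $M$. Then $\mathcal H^i_B(\Q_Z)=0$ for $i<\lfloor(n-1)/c\rfloor$.
\end{lem}

\begin{proof}
Choose a Whitney stratification and pass to normal slices. This reduces us to the case
where $B$ is a point and $n'=\dim M\ge n$. By \cite{Faltings}, the local cohomological
dimension of $Z$ in $M$ at this point is at most $n'-\lfloor(n'-1)/c\rfloor$. By
\cite{Ogus,RSW}, the group $H^i_B(Z,\Q)$ vanishes when $i$ is less than $n'$ minus the
local cohomological dimension.
\end{proof}

Let $\cS_{g,1}(r)$ and $\cS_{g,1}(\ge r)$ be the universal curves over our loci. They are
preimages of subvarieties of $\OG$ of codimension $\binom r2$, so all their components
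have codimension at most $\binom r2$. By Corollary \ref{badcodim} and Lemma \ref{depth},
for $g\gg0$ they have the same cohomology in degrees $\le d$ as their intersections with
$S^\circ$.

\subsection{Conclusions}
We will use that the cohomology of a base is a natural direct summand of the cohomology
of a family of genus $g$ curves over it. The retraction is multiplication by
$\psi/(2g-2)$ followed by pushforward.

\begin{proof}[Proof of Theorem \ref{main}]
Since $O_r$ is an affine bundle over $\Gr(r,\Lambda)$, we have
$H^*_G(O_r)=\Q[\psi,c_1,\dots,c_r]$ in low degrees. By Proposition \ref{orbits},
\[
H^*(\cS_{g,1}(r))=R[\psi,c_1,\dots,c_r]
\]
in degrees $\le d$. So $R[c_1,\dots,c_r]$ injects into $H^*(\cS_g(r))$ in these degrees.
Applying the retraction shows that $H^*(\cS_g(r))$ is spanned in these degrees by
monomials in the $c_i$ and the kappa classes. The odd kappa classes are polynomials in
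the $c_i$, so the map is also surjective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lefschetz}]
Let $\Omega$ be the closure of $O_r$, and let $i_k:O_k\to\OG$ be the inclusions. The sheaf
$\Q_\Omega$ is an iterated extension of the complexes $Ri_{k*}i_k^!\Q_\Omega$. The
cohomology sheaves of $i_k^!\Q_\Omega$ lie in degrees $\ge0$. They are constant, because
$O_k$ is a simply connected orbit of a connected group. By Lemma \ref{depth}, they lie in
degrees $>d+1$ once $k$ exceeds a bound that depends on $r$ and $d$. Applying Proposition
\ref{orbits} to the remaining $k$, we find that $\Phi(\Omega)$ vanishes in degrees
$\le d+1$. So does $\Phi(\OG)$.

The complement of $\Omega$ in $\OG$ is a union of orbits $O_k$ with $k<r$. These are
affine bundles of large rank, so they have no compactly supported cohomology in low
degrees. Hence $H^*_G(\OG)\to H^*_G(\Omega)$ is an isomorphism in low degrees. This proves
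the theorem for the universal curves, and the retraction gives it for the bases.
\end{proof}

\begin{proof}[Proof of Corollary \ref{picard}]
Locally $\cS_g(r)$ is cut out by $\binom r2$ equations, so the obstructed curves have
large codimension in each of its components. The unobstructed part is smooth of the
expected dimension. By Lemma \ref{depth} and Theorem \ref{main}, it is connected, with
$H^1=0$ and $H^2=\Q\lambda_1$. So $\cS_g(r)$ is an irreducible normal local complete
intersection, and its Picard group injects into that of the unobstructed part. For a
smooth Deligne--Mumford stack with quasi-projective coarse space and $H^1=0$, the first
Chern class embeds $\Pic\otimes\Q$ in $H^2$. The corollary follows.
\end{proof}

\end{document}
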